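\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm,a4wide}
\usepackage[titletoc,title]{appendix}
\numberwithin{equation}{section}
\newtheorem{theo}{Theorem}[section]
\newtheorem{prop}[theo]{Proposition}
\newtheorem{lem}[theo]{Lemma}
\newtheorem{cor}[theo]{Corollary}
\newtheorem{claim}[theo]{Claim}
\newtheorem{defi}[theo]{Definition}
\newcommand{\RR}{\mathbb R}
\newcommand{\cM}{\mathcal M}
\newcommand{\cF}{\mathcal F}
\newcommand{\Si}{\Sigma}
\newcommand{\ee}{\epsilon}
\newcommand{\Na}{\nabla}
\newcommand{\p}{\partial}
\newcommand{\Ric}{\mathrm{Ric}}
\newcommand{\spt}{\operatorname{spt}}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\dv}{\operatorname{div}}

\title{The multiplicity problem of the mean curvature flow\\ at infinite time}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
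We prove that, as time tends to infinity, a mean curvature flow of embedded surfaces in a closed three-manifold can acquire multiplicity only along stable minimal surfaces. If the metric is real analytic or bumpy, the flow has a unique limit.
\end{abstract}

\tableofcontents

\section{Introduction}

Let $(N,g)$ be a closed Riemannian three-manifold. A family of closed embedded surfaces $M_t\subset N$ is a mean curvature flow if it moves with normal velocity
\begin{equation}\label{eq:MCF}
\Big(\frac{\p x}{\p t}\Big)^{\perp}=\vec H .
\end{equation}
If the flow survives for all time, then every sequence of times tending to infinity has a subsequence along which $M_t$ converges in the sense of measures to
\begin{equation}\label{eq:limit}
V=m_1\Si_1+\cdots+m_l\Si_l ,
\end{equation}
where the $\Si_i$ are disjoint connected closed embedded minimal surfaces and the $m_i$ are positive integers (see Ilmanen \cite{Ilm95} and Mramor--Sun \cite{MS}). We call $V$ a \emph{limit} of the flow, and the $\Si_i$ its \emph{components}.

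For blow-up limits at a finite singular time, Ilmanen conjectured that all multiplicities are one. For surfaces this was proved by Li--Wang \cite{LW1,LW2} under bounds on the mean curvature, and by Bamler--Kleiner \cite{BK} in general; see \cite{Alt} for another proof and Han--Wang \cite{HW} for a conditional result in higher dimensions. At infinite time the same statement is false: Chen--Sun \cite{ChenSun} constructed smooth connected flows that converge with multiplicity two. Two questions therefore arise. Which minimal surfaces can carry multiplicity? Does the limit depend on the sequence of times? To our knowledge both have remained open for general flows of surfaces. In this paper we answer the first for every metric, and the second for analytic and for bumpy metrics.

For a connected closed minimal surface $\Si$, let $\lambda(\Si)$ be the largest eigenvalue of the operator
\[
L=\Delta+|A|^2+\Ric(\nu,\nu)
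\]
acting on functions. We call $\Si$ \emph{stable} if $\lambda(\Si)\le0$, and \emph{unstable} otherwise. For one-sided $\Si$ this is the stability of its two-sided double cover. Our results hold for smooth flows on $[0,\infty)$, and more generally for the \emph{admissible} flows of Definition \ref{def:adm}, which may pass through singularities.

\begin{theo}\label{theo:main}
For an admissible flow in a closed Riemannian three-manifold, the following hold.
\begin{enumerate}
\item[(1)] Every unstable component of every limit has multiplicity one, and the convergence near it is smooth.
\item[(2)] All limits have the same stable components, with the same multiplicities.
\end{enumerate}
\end{theo}

The examples of Chen--Sun show that the word ``unstable'' cannot be removed from (1).

\begin{cor}\label{cor:unique}
If $g$ is real analytic, or if no closed embedded minimal surface has a nontrivial Jacobi field, then every admissible flow has exactly one limit.
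\end{cor}

\begin{cor}\label{cor:ric}
If $\Ric>0$, then every admissible flow is smooth for all large times. Every sequence of times tending to infinity has a subsequence along which the flow converges smoothly, with multiplicity one, to a connected embedded minimal surface.
\end{cor}

Theorem \ref{theo:main} has counterparts in the elliptic theory. A sequence of minimal surfaces of bounded genus and area can converge with multiplicity only to a stable surface (Choi--Schoen \cite{CS}; see Sharp \cite{Sharp} for bounded index). In min-max theory, the corresponding conjecture of Marques--Neves was proved by Chodosh--Mantoulidis \cite{CMan}, Zhou \cite{Zhou} and Wang--Zhou \cite{WZ} in its various settings. Theorem \ref{theo:main} is the version of this principle for the gradient flow of area.

Under a convexity condition, the long-time behavior has been understood since the work of White \cite{White00}. A mean convex flow moves in one direction, so it has a unique limit, and this limit is stable. Without convexity, Mramor--Sun \cite{MS} obtained the limits (\ref{eq:limit}) for flows through singularities, and showed that one can reach stable limits by perturbing the flow. We neither assume convexity nor perturb the flow.

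\medskip
We now outline the proof. It rests on the idea by which Li--Wang \cite{LW1} solved the extension problem in $\RR^3$. The gap between two collapsing sheets is a positive solution of the linearized flow. The necks joining the sheets are too small to affect it. Hence the gap must grow if the limit is unstable. In \cite{LW1} a pointwise bound on $H$ keeps the necks still. Here we only know that $\iint H^2$ is small, and the proof has two steps.

\medskip
\emph{Step 1. The necks are negligible.}

We remove every point at which the flow fails, at some small scale, to look like a union of parallel planes. This needs two facts.
\begin{itemize}
\item A two-sided, long-time flatness theorem, which takes the place of the pseudolocality theorem of \cite{LW1}.
\item A capacity estimate for the removed set.
\end{itemize}
By the first fact, a neck of size $r$ either dissipates area or stays in place for a time much longer than $r^2$. So the necks are covered by long thin cylinders in space-time. The Gauss--Bonnet theorem bounds the total length of these cylinders, and the logarithmic cutoff used by Gulliver--Lawson \cite{GL} and in \cite{LW1} shows that they have small capacity.

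\medskip
\emph{Step 2. The sheets separate.}

Let $d$ be the distance from a point of the flow to the neighboring sheet. Again two facts are needed.
\begin{itemize}
\item A differential inequality for $\log d$ whose potential converges to that of $L$.
\item An almost decreasing quantity which measures the set where $d$ is small.
\end{itemize}
Together they show that, near an unstable limit, a lower bound for $d$ valid outside a set of small area doubles in bounded time. This cannot go on forever.

\medskip
The use of the logarithm of the gap is taken from \cite{LW1}. An intrinsic separation function, controlled through an integral estimate, is central in \cite{BK}. The new points are the covering by long cylinders and the bounded quantity in Step 2. The latter removes the need for a Harnack inequality and for an upper bound on the normalized gap. We do not claim uniqueness of the unstable components for arbitrary smooth metrics, and the argument is specific to surfaces.

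Section 2 collects known facts. Section 3 carries out Step 1 and Section 4 carries out Step 2. Theorem \ref{theo:main} and its corollaries are proved in Section 5. Two local computations are placed in the appendices.

\section{Preliminaries}

We fix an isometric embedding $N\subset\RR^D$, which is used to rescale the flow. Geodesic balls of $N$ are denoted by $B_r(x)$.

Let $\{\mu_t\}_{t\ge0}$ be a two-dimensional integral Brakke flow in $N$ of finite mass. Its \emph{track} $\cM$ is the support of $d\mu_t\,dt$ in $N\times(0,\infty)$, and $M_t$ is the slice of $\cM$ at time $t$. A point of $\cM$ is \emph{regular} if, in a space-time neighborhood of it, $\mu_t$ is the area measure of a smooth embedded solution of (\ref{eq:MCF}). Otherwise it is \emph{singular}. A time is regular if its slice has no singular point.

\begin{defi}\label{def:adm}
The flow is \emph{admissible} if $\mu_t\neq0$ for all $t$ and the following hold.
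\begin{enumerate}
\item[(1)] The singular set can be covered by cylinders $B_{r_i}(x_i)\times(t_i-r_i^2,t_i+r_i^2)$ with $\sum r_i^2$ arbitrarily small.
\item[(2)] The Euler characteristic of $M_t$ is bounded below over all regular times.
\end{enumerate}
\end{defi}

By (1), the regular times form an open set of full measure. Smooth flows on $[0,\infty)$ are admissible. The flows through singularities of \cite{BK}, used in closed three-manifolds in \cite{MS}, have bounded genus and a singular set of parabolic dimension at most one, so they are admissible when they do not vanish. We use no result of these two papers. From now on an admissible flow is fixed, and constants may depend on it.

We combine cutoff functions as follows. Fix a smooth $\Theta:[0,\infty)\to[0,1]$ with $\Theta(0)=1$ and $\Theta=0$ on $[1,\infty)$. Given finitely many smooth $\chi_i:N\times\RR\to[0,1]$, put $\zeta=\Theta(\sum\chi_i^2)$. Then $\zeta=0$ where some $\chi_i$ equals one, $\zeta=1$ where all $\chi_i$ vanish, and by the Cauchy--Schwarz inequality
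\begin{equation}\label{eq:combine}
|\Na\zeta|^2+|\p_t\zeta|\le C\sum_i\big(|\Na\chi_i|^2+|\p_t\chi_i|\big).
\end{equation}

\begin{lem}\label{lem:basic}
We have $\int_0^\infty\!\int H^2\,d\mu_t\,dt<\infty$. There is $\Lambda$ such that the following hold for $t\ge1$.
\begin{enumerate}
\item[(1)] $\mu_t(B_r(x))\le\Lambda r^2$ for all $x$ and $r$, and the singular points have $\mu_t$-measure zero.
\item[(2)] $\int|A|^2\,d\mu_t\le\int H^2\,d\mu_t+\Lambda$ if $t$ is regular.
\item[(3)] For $t'>t$ and $\psi\in C^1(N)$,
\[
|\mu_{t'}(\psi)-\mu_t(\psi)|\le\int_t^{t'}\!\!\int\big(|\psi|H^2+|\Na\psi||H|\big)\,d\mu_s\,ds .
\]
\end{enumerate}
\end{lem}

\begin{proof}
The first assertion is Brakke's inequality. The area bound follows from Huisken's monotonicity formula \cite{Hui}, and together with Definition \ref{def:adm}(1) it gives the rest of (1). Part (2) follows from the Gauss equation and the Gauss--Bonnet theorem.

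For (3), cover the singular points in $[t,t']$ by finitely many cylinders with $\sum r_i^2$ small. Take standard cutoffs $\chi_i$ for these cylinders and form $\zeta$ as above. By (1) and (\ref{eq:combine}),
\begin{equation}\label{eq:singcut}
\sup_s\mu_s(\{\zeta<1\})+\iint\big(|\Na\zeta|^2+|\p_t\zeta|\big)\le C\sum r_i^2 .
\end{equation}
Apply the evolution formula of smooth flows to $\mu_s(\psi\zeta)$ and let $\sum r_i^2\to0$.
\end{proof}

We need the following standard properties of Brakke flows. For (1) see \cite{Ilm94}. Part (2) is Brakke's regularity theorem \cite{Brakke,KT,Ton}. For (3) see \cite{Ilm94,HeW}.

\begin{theo}\label{theo:brakke}
Let $\mu^k_t$ be time translates or parabolic rescalings of the flow, with uniformly bounded area ratios, and suppose that $d\mu_t^k\,dt$ converges to a static measure $dV\,dt$.
\begin{enumerate}
\item[(1)] Locally uniformly in $t$, we have $\mu_t^k\to V$, and $M_t^k\to\spt V$ in the local Hausdorff sense.
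\item[(2)] On any open set where $V$ is a smooth surface of multiplicity one, the flows converge locally smoothly, with multiplicity one.
\end{enumerate}
Moreover:
\begin{enumerate}
\item[(3)] A Brakke flow cannot enter an initially disjoint compact region whose smooth boundary moves inward with speed at least its inward mean curvature.
\end{enumerate}
\end{theo}

\begin{theo}[\textbf{Compactness of almost minimal surfaces}]\label{theo:ilm}
Let $g_k\to g$ be smoothly converging metrics on a three-manifold. Let $M_k$ be smooth properly embedded surfaces with locally bounded area, locally bounded $\int|A|^2$, and $\int H^2\to0$ locally. Then a subsequence converges as varifolds to a smooth properly embedded minimal surface with locally constant integer multiplicity. The integral of $|A|^2$ is lower semicontinuous under this convergence.
\end{theo}

This is the compactness argument of Ilmanen \cite{Ilm95}. Away from the locally finite set where $|A|^2$ concentrates, Simon's decomposition \cite[Lemma 2.1]{Simon93} splits $M_k$ into disjoint discs with area ratio close to one. Their limits are smooth by Allard's theorem, and they coincide or are disjoint by the maximum principle. The remaining points are removable \cite{White87}.

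The Michael--Simon inequality \cite{MiS} gives a constant $C_S=C_S(N)$ such that
\begin{equation}\label{eq:MS}
\|h\|_{L^2(M)}\le C_S\int_M\big(|\Na h|+|H|h+h\big)
\end{equation}
for every closed immersed surface $M$ in $N$ and every Lipschitz $h\ge0$. We fix
\begin{equation}\label{eq:a}
a=\frac1{20\,C_S^2}.
\end{equation}
Taking $h=1$ shows that every closed minimal surface has area at least $20a$.

Let $\Omega$ be the set of weak limits of $\mu_{t_k}$ along sequences $t_k\to\infty$.

\begin{lem}\label{lem:omega}
The set $\Omega$ is compact and connected, and its elements are nonzero and have the form (\ref{eq:limit}). If $\mu_{t_k}\to V$, then $\mu_{t_k+s}\to V$ locally uniformly in $s$.
\end{lem}

\begin{proof}
By Lemma \ref{lem:basic}(3), the path $t\mapsto\mu_t$ is continuous and its oscillation on intervals of fixed length tends to zero. This gives the last assertion and the connectedness of the compact set $\Omega$. There are regular times $t_k'\in[t_k,t_k+1]$ with $\int H^2\,d\mu_{t_k'}\to0$, so Lemma \ref{lem:basic}(2) and Theorem \ref{theo:ilm} give (\ref{eq:limit}). Finally $V\ne0$ by Theorem \ref{theo:brakke}(1).
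\end{proof}

\section{Weak compactness of the flow}

In this section we show that at large times the flow looks like parallel planes at all small scales, except on a set of small capacity. We also show that its curvature converges in measure.

\subsection{The flatness theorem}

For $X=(x,t)\in\cM$ and $r>0$, let $\mu^{X,r}$ be the measure on $\RR^D\times\RR$ obtained from $d\mu_s\,ds$, $s\ge1$, by moving $X$ to the origin and dilating parabolically by $1/r$. These measures lie in a weakly compact set, on which we fix a metric for the weak topology. Let $\cF$ be the closed subset of static measures that are finite sums, with integer multiplicities, of parallel planes in a three-dimensional linear subspace. Put
\[
\delta(X,r)=\dist(\mu^{X,r},\cF).
\]
This is a continuous function. As $r\to0$ it tends to zero locally uniformly on the regular set.

\begin{theo}[\textbf{Long-time, two-sided flatness}]\label{theo:flat}
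For every $\ee>0$ there is $c=c(\ee)\in(0,1)$ with the following property. Let $X=(x,t)\in\cM$ with $t\ge2$, and let $Q\ge1/c$, $r\le c$ and $Qr^2\le1$. If
\[
\int_{t-Qr^2}^{t+Qr^2}\!\!\int_{B_{r/c}(x)}\big(|A|^2+Q^2H^2\big)\,d\mu_s\,ds\le c\,Qr^2,
\]
then $\delta(X,r)<\ee$.
\end{theo}

It is essential that $c$ does not depend on $Q$.

\begin{proof}
Take counterexamples with $c\to0$, and rescale them so that $X=0$ and $r=1$. Then $\iint H^2\le c/Q$ on $B_{1/c}\times(-Q,Q)$. Let $\psi$ be a fixed test function. By Lemma \ref{lem:basic}(1) and (3), the oscillation of $\mu_s(\psi)$ on $(-Q,Q)$ is at most
\[
C_\psi\big(c/Q+(c/Q)^{1/2}Q^{1/2}\big)\longrightarrow0 .
\]
At some regular time in $(-Q,Q)$ we have $\int_{B_{1/c}}|A|^2\le c$. By Theorem \ref{theo:ilm}, a subsequence of these slices converges to an embedded totally geodesic surface in $\RR^3$, that is, to a sum of parallel planes. The sum is finite by the area bound. Hence $\delta(X,r)\to0$, a contradiction.
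\end{proof}

\subsection{The capacity estimate}

We say that $X\in\cM$ is \emph{$(\ee,\rho)$-flat} if it is regular and $\delta(X,r)<\ee$ for all $r\in(0,\rho]$. The $(\ee,\rho)$-flat points form an open subset of $\cM$.

\begin{prop}\label{prop:cap}
For $\ee,T>0$ there is a constant $C=C(\ee,T)$ with the following property. For every sufficiently large $Q$ there are $\rho\in(0,\ee]$ and $t_*$ such that, for each $t_0\ge t_*$, there is a smooth function $\zeta:N\times[t_0,t_0+T]\to[0,1]$ satisfying:
\begin{enumerate}
\item[(1)] every point of $\cM\cap\spt\zeta$ is $(\ee,\rho)$-flat;
\item[(2)] $\displaystyle\sup_{t}\mu_t(\{\zeta<1\})+\int_{t_0}^{t_0+T}\!\!\int\big(|\Na\zeta|^2+|\p_t\zeta|\big)\,d\mu_t\,dt\le\frac{C}{\log Q}$.
\end{enumerate}
\end{prop}

\begin{proof}
Let $c=c(\ee)$, and choose $\rho\le\min\{c,\ee\}$ so small that $50Q\rho^2\le1$ and $5Q^{1/4}\rho/c$ is less than the injectivity radius. By Lemma \ref{lem:basic}, if $t_0\ge t_*(Q)$, the measure
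\[
\mathfrak m=(|A|^2+Q^2H^2)\,d\mu_t\,dt
\]
has mass at most $C(T)$ on $N\times[t_0-1,t_0+T+1]$.

Let $\mathcal B$ be the compact set of points of $\cM$, with time in $[t_0,t_0+T]$, that are not $(\ee,\rho)$-flat. By Theorem \ref{theo:flat}, each regular point of $\mathcal B$ is the center of a cylinder
\[
B_{r/c}(x)\times(t-Qr^2,t+Qr^2),\qquad r\le\rho,
\]
of $\mathfrak m$-measure greater than $cQr^2$. These cylinders are the balls of radius $r$ for the metric $\max\{c\dist(x,x'),(|t-t'|/Q)^{1/2}\}$. By the Vitali covering lemma, the regular points of $\mathcal B$ are covered by cylinders
\begin{equation}\label{eq:vitali}
B_{5r_i/c}(x_i)\times(t_i-25Qr_i^2,\,t_i+25Qr_i^2),\qquad\text{with}\qquad\sum Qr_i^2\le C(T)/c .
\end{equation}
Cover the singular points of $\mathcal B$ as in Definition \ref{def:adm}, with the sum of the squared radii at most $1/Q$. Then pass to a finite subcover of $\mathcal B$. The singular cylinders are handled by (\ref{eq:singcut}).

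For a cylinder in (\ref{eq:vitali}), take $\chi_i(x,t)=\xi_i(x)\omega_i(t)$, equal to one on the cylinder. Here $\xi_i$ is a smooth logarithmic cutoff between the radii $5r_i/c$ and $5Q^{1/4}r_i/c$. The function $\omega_i$ is supported in $|t-t_i|\le50Qr_i^2$ and has total variation $2$. The area bound gives
\[
\iint|\Na\chi_i|^2\le\frac{C\,Qr_i^2}{\log Q},\qquad
\iint|\p_t\chi_i|+\sup_t\mu_t(\{\chi_i>0\})\le C\,Q^{1/2}r_i^2 .
\]
Combine all the cutoffs as in (\ref{eq:combine}) and sum using (\ref{eq:vitali}). This gives (2). Since $\zeta$ vanishes on a neighborhood of $\mathcal B$, we also have (1).
\end{proof}

\subsection{Convergence of the curvature}

Suppose that $\mu_{t_k}\to V$, and let $\Si$ be a component of $V$. Let $U$ be a small tubular neighborhood of $\Si$ whose closure meets no other component. We extend functions from $\Si$ to $U$ by the nearest point projection. By Theorem \ref{theo:brakke}(1), for fixed $T$ the sets $M_t\cap U$, $t\in[t_k,t_k+T]$, converge to $\Si$ in the Hausdorff sense.

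\begin{prop}\label{prop:curv}
With respect to $d\mu_t\,dt$ on $U\times[t_k,t_k+T]$, the tangent planes of $M_t$ converge in measure to those of $\Si$, and $|A|^2-|A_\Si|^2\to0$ in measure.
\end{prop}

\begin{proof}
Let $z$ be the locally defined signed distance to $\Si$. Since $\dv_{M_t}(z\Na z)=|\Na^{M_t}z|^2+O(|z|)$, the first variation formula gives
\[
\iint|\Na^{M_t}z|^2\le C\sup|z|\iint(1+|H|)\longrightarrow0 .
\]
This proves the first assertion.

For the second, work in a coordinate ball in which $\Si=\{x_3=0\}$, and let $\psi\geq0$ be a cutoff function supported in it. At a regular time, let $n$, $B$ and $K_e=\det B$ be the unit normal, the second fundamental form and the Gauss curvature of $M_t$ for the Euclidean metric of these coordinates. Put $\tau=(1-n_3^2)^{1/2}$. In the rest of the proof we use the Euclidean area element. We know that $\iint\tau^2\to0$ and that $\iint|B|^2$ is bounded.

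We have $A=\varpi(x,n)\big(B+\Gamma(x,n)\big)$, with $\varpi>0$ and $\Gamma$ smooth, and $B=0$ for the surface $\Si$. So it suffices to show that $B\to0$ in measure. Since $\Si$ is minimal, $|\tr_gB|\le C(|H|+|x_3|+\tau)$, and therefore $\iint(\tr_gB)^2\to0$. Moreover $|B|_g^2=(\tr_gB)^2-2\det_gB$, and $\det_gB$ is a multiple of $K_e$ by a factor bounded between positive constants. Hence
\begin{equation}\label{eq:B}
c_0|B|^2\le C(\tr_gB)^2-K_e\qquad\text{for some }c_0>0 .
\end{equation}

Fix a small $\eta>0$. Let $h:S^2\to[0,1]$ be smooth and rotationally symmetric, with $h=1$ where $\tau\le\eta$ and $h=0$ where $\tau\ge2\eta$. Its mean value $\bar h$ is at most $C\eta^2$. Write $(h-\bar h)\,dA_{S^2}=d\vartheta$, with $\vartheta$ a rotationally symmetric one-form. Then $\vartheta$ vanishes at the poles, so $|\vartheta|\le C_\eta\tau$. The Gauss map pulls $dA_{S^2}$ back to $K_e$ times the area form. By Stokes' theorem,
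\[
\Big|\iint\psi\,(h(n)-\bar h)K_e\Big|\le C_\eta\iint\tau|B|\longrightarrow0 .
\]
Multiplying (\ref{eq:B}) by $\psi h(n)$ and integrating, we obtain
\[
\limsup_{k\to\infty}\iint_{\{\tau\le\eta\}}\psi|B|^2\le C\eta^2,
\]
with $C$ independent of $\eta$. The measure of $\{\tau>\eta\}$ tends to zero and $\eta$ is arbitrary. Thus $B\to0$ in measure.
\end{proof}

\section{Multiplicity-one convergence to unstable surfaces}

The goal of this section is the following result.

\begin{theo}\label{theo:one}
Every unstable component of every $V\in\Omega$ has multiplicity one.
\end{theo}

We first set aside the stable components (Proposition \ref{prop:stable}). We then define the separation function $d$ and state its differential inequality (Lemmas \ref{lem:structure} and \ref{lem:ineq}). This leads to the decay estimate of Proposition \ref{prop:decay}, which we iterate in Claim \ref{claim:double}.

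\subsection{The stable part of the limit}

\begin{prop}\label{prop:stable}
Let $\Si$ be a stable component of some $V_0\in\Omega$. Then $\Si$ has a neighborhood on which every $V\in\Omega$ coincides with $V_0$.
\end{prop}

\begin{proof}
\emph{Step 1. There is a neighborhood of $\Si$ in which no element of $\Omega$ has a component other than $\Si$.}

If $\Si$ is one-sided, pass to the double cover of a tubular neighborhood. Let $w$ be the function of Lemma \ref{lem:foliation}. Its level sets foliate a neighborhood of $\Si=\{w=0\}$, and the upward mean curvature of the leaf $\{w=s\}$ has the sign of a continuous function $b(s)$.

Suppose that arbitrarily small neighborhoods contain components $\Gamma\neq\Si$. By Lemma \ref{lem:foliation}, $w$ does not change sign on $\Gamma$; after passing to a subsequence we may assume $w\ge0$. By the strong maximum principle, $w_-=\min_\Gamma w>0$. Put $w_+=\max_\Gamma w$. Comparing $\Gamma$ with the leaves that touch it gives $b(w_-)\le0\le b(w_+)$. So some leaf between $w_-$ and $w_+$ is minimal, and minimal leaves accumulate at $\Si$ from above.

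Fix a minimal leaf $\{w=s_1\}$, $s_1>0$, such that $\spt V_0$ misses $\{0<w\le s_1\}$. Let $\{w=s_2\}$ be any minimal leaf with $0<s_2<s_1$. Since $V_0$ is a limit, the slab $\{s_2\le w\le s_1\}$ is disjoint from $M_t$ at some time. By Theorem \ref{theo:brakke}(3) it is disjoint from $M_t$ at all later times. As $s_2$ can be arbitrarily small, no element of $\Omega$ meets $\{0<w<s_1\}$. This contradicts the existence of the surfaces $\Gamma$.

\emph{Step 2.} For $j\ge0$, let $\Omega_j$ be the set of $V\in\Omega$ that contain $\Si$ as a component with multiplicity $j$. Weak convergence in $\Omega$ implies Hausdorff convergence of the supports, by the monotonicity formula. So if $V\in\Omega_j$ with $j\ge1$, Step 1 shows that every nearby element of $\Omega$ equals $j\Si$ on a fixed neighborhood of $\Si$. In particular $\Omega_j$ is open. The set $\Omega_0$ is open too, because a limit of elements containing $\Si$ contains $\Si$. By Lemma \ref{lem:omega}, $\Omega=\Omega_j$ for a single $j$. The compactness of $\Omega$ gives one neighborhood that works for all $V$.
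\end{proof}

\subsection{The separation function}

Fix $\bar r>0$ smaller than the injectivity radius. For a regular point $X=(x,t)$, consider the geodesics from $x$ that make an angle at most $\pi/4$ with the normal line of $M_t$. Let $d(X)$ be the infimum of the positive lengths at which such a geodesic meets $M_t$, truncated at $\bar r$. Then $d>0$ at regular points. We put $d=0$ at singular points.

For a regular point $X$ and $\rho>0$, we also define
\[
\sigma(X)=\sup\Big\{r\le\rho:\ \mu_t(B_{r'}(x))\le\tfrac32\pi r'^2\ \text{ for all }r'\le r\Big\}>0 .
\]

\begin{lem}\label{lem:structure}
For every $\eta\in(0,1/8]$ there is $\ee>0$ with the following property. Let $\rho\le\ee$, let $X=(x,t)$ be $(\ee,\rho)$-flat with $t\ge2$, and put $\sigma=\sigma(X)$.
\begin{enumerate}
\item[(1)] We have $d\ge\sigma/2$ near $X$.
\item[(2)] If $\sigma<\rho$, then in $B_{3\sigma}(x)\times(t-\sigma^2,t+\sigma^2)$ the flow is the disjoint union of a smooth sheet through $X$ and a Brakke flow with slices $R_s$. At all points $(x',t')\in\cM$ near $X$,
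\[
d(x',t')=\dist(x',R_{t'})\le2\sigma ,
\]
and every shortest geodesic from $x'$ to $R_{t'}$ makes an angle at most $\eta$ with the normal line at $x'$.
\end{enumerate}
\end{lem}

\begin{proof}
Take counterexamples with $\ee\to0$ and rescale them by $\sigma$. A subsequence converges to a static sum of parallel planes, one of which contains the origin. The area ratio of the limit is at most $3/2$ for radii less than one. So the plane through the origin has multiplicity one, and the other planes have distance at least $1/\sqrt2$ from it. If $\sigma<\rho$, the limit has mass at least $3\pi/2$ in the closed unit ball, so there is another plane at distance less than one. By Theorem \ref{theo:brakke}, the sheet through the origin converges smoothly, and the rest of each slice converges to the other planes in the Hausdorff sense. All the assertions therefore hold for late terms of the sequence, a contradiction.
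\end{proof}

From now on $\p_t$, applied to a function on the flow, is the derivative along the normal motion. For $K>0$ and a regular point $y$, set
\[
q_K(y)=\Ric(\nu,\nu)+\min\{|A|^2,K^2\}.
\]

\begin{lem}\label{lem:ineq}
In the situation of Lemma \ref{lem:structure}(2), the following hold near $X$.
\begin{enumerate}
\item[(1)] Along the normal motion, $d(t'')\ge d(t')-C_X(t''-t')$ for $t''>t'$.
\item[(2)] Over the regular times, $d$ is locally Lipschitz, and it is locally semiconcave in space. If $\sigma\le\sigma_0(K,\eta)$, then almost everywhere
\begin{equation}\label{eq:logd}
(\p_t-\Delta)\log d\ge(1-\eta)|\Na\log d|^2+q_K(y)-C_Kd ,
\end{equation}
where $y$ is a nearest point of the other sheets.
\end{enumerate}
\end{lem}

\begin{proof}
Part (1) follows by comparing $R_s$ with shrinking balls, using Theorem \ref{theo:brakke}(3). Near a regular time $R_s$ is smooth, so $d$ is locally the minimum of a compact family of smooth functions. This gives the regularity in (2). The inequality (\ref{eq:logd}) is proved in Appendix \ref{app:A}.
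\end{proof}

\subsection{An almost decreasing quantity}

Let $\mu_{t_k}\to V$, and let $\Si$ and $U$ be as in Section 3.3. Let $\phi>0$ be a smooth function on $\Si$, and let $\beta\in\RR$ satisfy
\begin{equation}\label{eq:beta}
L\phi>\beta\phi .
\end{equation}
Given positive numbers $\theta_k\to0$, define on $M_{t_k+s}\cap U$
\[
f=\Big(1-\sqrt{\frac{d}{\theta_ke^{\beta s}\phi}}\;\Big)_+^3,\qquad G_k(s)=\int_Uf\phi^2\,d\mu_{t_k+s}.
\]
Thus $0\le f\le1$, and $G_k$ measures the set on which $d$ lies below the barrier $\theta_ke^{\beta s}\phi$. Recall the constant $a$ from (\ref{eq:a}).

\begin{prop}\label{prop:decay}
There is $\kappa=\kappa(\Si,\phi,\beta)>0$ with the following property. If $G_k(0)\le a\min\phi^2$ for all large $k$, then for every $T>0$
\[
\limsup_{k\to\infty}G_k(T)\le e^{-\kappa T}a\min\phi^2 .
\]
\end{prop}

\begin{proof}
Let $\gamma=\min(L\phi/\phi-\beta)>0$ and $q_\Si=|A_\Si|^2+\Ric(\nu_\Si,\nu_\Si)$. Choose $K$ so large that $q_K(y)\ge\max q_\Si$ whenever $|A|(y)\ge K$. Choose $\eta\le1/8$ with $2\eta\sup_U|\Na\log\phi|^2\le\gamma/2$, and take $\ee$ from Lemma \ref{lem:structure}.

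Fix $T$ and a large $Q$, and let $\rho$ and $\zeta$ be given by Proposition \ref{prop:cap} with $t_0=t_k$. Where $f>0$ we have $d\le C\theta_k$, and $C\theta_k<\rho/2$ for large $k$. So at each point of $\cM\cap\spt\zeta$, either $f$ vanishes nearby, or Lemma \ref{lem:structure}(2) applies with $\sigma\le C\theta_k$. In the second case Lemma \ref{lem:ineq} applies as well.

\medskip
\emph{Step 1. The potential converges.} We claim that
\begin{equation}\label{eq:pot}
\iint_{\{\zeta f>0\}}\big(q_\Si(x)-q_K(y(x))\big)_+\,d\mu_t\,dt\longrightarrow0 .
\end{equation}
The integrand is bounded, and it is $o(1)$ where $|A|(y(x))>K$. For $\alpha>0$, let $E_t$ be the set of $y\in M_t\cap U$ with $|A|(y)\le K$ and $q_K(y)<q_\Si(y)-\alpha$. By Proposition \ref{prop:curv}, $\int\mu_t(E_t)\,dt\to0$.

Suppose that $y=y(x)\in E_t$ at a regular time. By the definition of $d$, the open geodesic segment from $x$ to $y$ misses $M_t$. So $x$ is the first point at which one of the two normal geodesics from $y$ meets $M_t$, and it arrives at an angle at most $\eta$ with the normal. Since $d\,|A|(y)$ is small, the local map from $y$ to this intersection point has Jacobian at most $2$. By the area formula, these points $x$ have measure at most $4\mu_t(E_t)$. As $\alpha$ is arbitrary, (\ref{eq:pot}) follows.

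\medskip
\emph{Step 2. A differential inequality for $f$.} Put $v=\log d-\log(\theta_ke^{\beta s}\phi)$. On the flow we have $(\p_t-\Delta)\log\phi=-\tr_{TM_t}\Na^2\log\phi$, where $\Na^2$ is the ambient Hessian. Since $\Si$ is minimal, Proposition \ref{prop:curv} shows that this trace differs from
\[
\Delta_\Si\log\phi=L\phi/\phi-q_\Si-|\Na^\Si\log\phi|^2
\]
by a bounded term that tends to zero in measure. Together with (\ref{eq:logd}) and (\ref{eq:pot}), this gives
\[
(\p_t-\Delta)v\ge(1-\eta)|\Na v+\Na\log\phi|^2-|\Na\log\phi|^2+\gamma-\mathcal E_k ,
\]
where $\mathcal E_k\ge0$ and $\iint_{\{\zeta f>0\}}\mathcal E_k\to0$. By the choice of $\eta$,
\[
(\p_t-\Delta)v-2\langle\Na\log\phi,\Na v\rangle\ge\tfrac34|\Na v|^2+\tfrac\gamma2-\mathcal E_k .
\]
Now $f=F(v)$, where $F(v)=(1-e^{v/2})_+^3$. This function is $C^2$ and satisfies
\begin{equation}\label{eq:F}
-1\le F'\le0,\qquad F''\ge-\tfrac12|F'|,\qquad F\le C|F'|\ \text{ where }F\le\tfrac34 .
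\end{equation}
Therefore
\begin{equation}\label{eq:f}
(\p_t-\Delta)f-2\langle\Na\log\phi,\Na f\rangle\le-|F'|\Big(\tfrac14|\Na v|^2+\tfrac\gamma2\Big)+|F'|\,\mathcal E_k .
\end{equation}
At regular times $f$ is semiconvex, so the singular part of $\Delta f$ is nonnegative. Hence (\ref{eq:f}) also holds in the sense of distributions.

\medskip
\emph{Step 3. Integration.} Let $\tilde G(s)=\int_U\zeta^2f\phi^2\,d\mu_{t_k+s}$. The set $\cM\cap\spt\zeta$ is compact and consists of regular points. By Lemma \ref{lem:ineq}(1), $\tilde G(s)-C_ks$ is nonincreasing for some $C_k$. So an upper bound for $\tilde G'$ at almost every time can be integrated.

At almost every regular time, multiply (\ref{eq:f}) by $\zeta^2\phi^2$ and integrate by parts. We use
\[
\phi^2\big(\Delta f+2\langle\Na\log\phi,\Na f\rangle\big)=\dv(\phi^2\Na f),\qquad|\Na f|^2\le|F'||\Na v|^2
\]
to absorb the term containing $\Na\zeta$. Since the area element does not increase, we obtain
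\begin{equation}\label{eq:Gprime}
\tilde G'\le-c_1D+e_k,\qquad D=\int_U\zeta^2|F'|\big(|\Na v|^2+1\big)\,d\mu .
\end{equation}
Here $c_1=c_1(\phi,\gamma)>0$ and
\[
e_k=C\int\big(|\Na\zeta|^2+|\p_t\zeta|+H^2+|H|\big)\,d\mu+C\int_{\{\zeta f>0\}}\mathcal E_k\,d\mu ,
\]
with ambient derivatives of $\zeta$. By Proposition \ref{prop:cap} and Lemma \ref{lem:basic},
\begin{equation}\label{eq:ek}
\limsup_{k\to\infty}\int_0^Te_k\,ds\le\frac{C(T)}{\log Q}.
\end{equation}

\medskip
\emph{Step 4. Coercivity.} Suppose that $\tilde G(s)\le2a\min\phi^2$ at a regular time, and let $h=\zeta(f-\frac12)_+$ on $M_{t_k+s}\cap U$. If $Q$ is large, then $\mu(\{\zeta<1\})\le a$, and so $\mu(\{h>0\})\le5a=(2C_S)^{-2}$. By (\ref{eq:MS}) and the Cauchy--Schwarz inequality,
\[
\|h\|_{L^2}\le\|\Na h\|_{L^2}+\|H\|_{L^2}.
\]
Where $f>3/4$ we have $\zeta^2\le16h^2$. Where $f\le3/4$ we use (\ref{eq:F}). It follows that
\[
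\tilde G\le C\Big(D+\int(|\Na\zeta|^2+H^2)\,d\mu\Big),\qquad C=C(\phi).
\]
Insert this into (\ref{eq:Gprime}) and enlarge the constant in $e_k$. We get
\[
\tilde G'\le-\kappa\tilde G+e_k\qquad\text{a.e. on }\{\tilde G\le2a\min\phi^2\},
\]
where $\kappa>0$ does not depend on $T$, $Q$ or $k$. By hypothesis $\tilde G(0)\le a\min\phi^2$. By (\ref{eq:ek}), if $Q$ and then $k$ are large, $\tilde G$ stays below $2a\min\phi^2$ on $[0,T]$. Hence
\[
\limsup_{k\to\infty}\tilde G(T)\le e^{-\kappa T}a\min\phi^2+\frac{C(T)}{\log Q}.
\]
Finally $G_k(T)\le\tilde G(T)+C(T)/\log Q$. Letting $Q\to\infty$ proves the proposition.
\end{proof}

\subsection{Proof of the multiplicity-one convergence}

By Proposition \ref{prop:stable}, all elements of $\Omega$ have the same stable components. Their union has an open neighborhood $W$ whose closure meets no unstable component of any limit. If there are no stable components, take $W=\emptyset$. We say that the flow is \emph{$\theta$-separated at time $t$} if
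\[
\mu_t\big(\{d<\theta\}\setminus W\big)\le a .
\]
At each time $t\geq1$ this holds for some $\theta>0$, since $d>0$ almost everywhere.

\begin{claim}\label{claim:double}
There are $t_0,\theta_0,T>0$ with the following property. If the flow is $\theta$-separated at a time $t\ge t_0$, and $0<\theta\le\theta_0$, then it is $2\theta$-separated at some time in $[t+1,t+T]$.
\end{claim}

\begin{proof}
Otherwise there are $t_k\to\infty$ and $\theta_k\to0$ such that the flow is $\theta_k$-separated at $t_k$, but is not $2\theta_k$-separated at any time in $[t_k+1,t_k+k]$. We may assume that $\mu_{t_k}\to V$. Let $\Si$ be an unstable component of $V$, with a tubular neighborhood $U$ disjoint from $W$. Let $\phi_1$ be the positive first eigenfunction of $L$ on $\Si$, with $\max\phi_1=1$ and eigenvalue $\lambda>0$.

We apply Proposition \ref{prop:decay} twice, using that $f\ge1/8$ wherever $d$ is at most a quarter of the barrier.

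First take $\phi=1$ and $\beta=\beta_1=-1-\max|\Ric|$. Then (\ref{eq:beta}) holds and $G_k(0)\le a$. Fix $T_1\ge1$ and put $\theta_k'=\frac14e^{\beta_1T_1}\theta_k$. If $T_1$ is large enough, then for all large $k$
\[
\mu_{t_k+T_1}\big(\{d<\theta_k'\}\cap U\big)\le a\min\phi_1^2 .
\]

Next start at the times $t_k+T_1$, which have the same limit $V$. Take $\phi=\phi_1$, $\beta=\lambda/2$ and the numbers $\theta_k'$. The last inequality gives the hypothesis of Proposition \ref{prop:decay}. So for every $T_2>0$
\[
\limsup_{k\to\infty}\mu_{t_k+T_1+T_2}\Big(\Big\{d<\tfrac14e^{\lambda T_2/2}\theta_k'\min\phi_1\Big\}\cap U\Big)\le8a\,e^{-\kappa T_2}.
\]
For large $T_2$ the threshold for $d$ exceeds $2\theta_k$, and the right-hand side is as small as we wish.

There are finitely many unstable components, so we can use the same $T_1$ and $T_2$ for all of them. For large $k$, the set $M_{t_k+T_1+T_2}\setminus W$ lies in the union of their neighborhoods $U$. Hence the flow is $2\theta_k$-separated at time $t_k+T_1+T_2$, a contradiction.
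\end{proof}

\begin{proof}[Proof of Theorem \ref{theo:one}]
Start at time $t_0$ and apply Claim \ref{claim:double} repeatedly. Note that $\theta$-separation implies $\theta'$-separation for $\theta'<\theta$. We obtain times tending to infinity, with gaps at most $T$, at which the flow is $\theta_0$-separated. By Lemma \ref{lem:omega}, every $V\in\Omega$ is the limit along a subsequence $t_k$ of these times.

Suppose that an unstable component $\Si$ of $V$ has multiplicity $m\ge2$. Take $\ee$ from Lemma \ref{lem:structure} with $\eta=1/8$. By Proposition \ref{prop:cap} there is $\rho\le\ee$ such that, for large $k$, the points of $M_{t_k}$ that are not $(\ee,\rho)$-flat have measure at most $a$.

Since $\mu_{t_k}\to m\Si$ on $U$, for each small fixed $r$ and all large $k$ we have $\mu_{t_k}(B_r(x))>\frac32\pi r^2$ at every $x\in M_{t_k}\cap U$. So $\sigma\to0$ uniformly on the regular points of $M_{t_k}\cap U$. By Lemma \ref{lem:structure}(2), $d<\theta_0$ at all the flat points of this set when $k$ is large. These points have measure at least $m|\Si|-a-o(1)\ge39a-o(1)$. This contradicts $\theta_0$-separation.
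\end{proof}

\section{Proof of the main theorem}

\begin{proof}[Proof of Theorem \ref{theo:main}]
The multiplicity statement in (1) is Theorem \ref{theo:one}, and the smoothness of the convergence then follows from Theorem \ref{theo:brakke}(2). Part (2) is Proposition \ref{prop:stable}.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:unique}]
Let $W$ be as in Section 4.4. All limits agree on $W$. They miss $\p W$, and outside $W$ they have multiplicity one. By Theorem \ref{theo:brakke}, for all large $t$ the set $M_t\setminus W$ is either empty or a smooth flow of closed embedded surfaces. In the second case it converges smoothly to a minimal surface along a subsequence. The area functional satisfies the \L ojasiewicz--Simon inequality at this surface if $g$ is analytic, and also if the surface has no nontrivial Jacobi field. Simon's theorem \cite{Simon83} then shows that $M_t\setminus W$ converges as $t\to\infty$.
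\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:ric}]
The test function $1$ shows that $\lambda(\Si)>0$ for every closed minimal surface $\Si$. By Theorem \ref{theo:main}, every limit has multiplicity one and is attained smoothly. If there were singular points at times $t_k\to\infty$, Theorem \ref{theo:brakke}(2) applied along a subsequence would give a contradiction. Each limit is connected by Frankel's theorem \cite{Frankel}.
\end{proof}

\begin{appendices}

\section{The differential inequality for the separation}\label{app:A}

We prove (\ref{eq:logd}). The computation is a second variation of length, in the manner of Frankel \cite{Frankel}, with the variation at the far endpoint chosen so as to produce the term $|A|^2$.

Let $t$ be a regular time. Let $x$ be a point at which $d$ is differentiable in time and twice differentiable in space; almost every point is of this kind. Let $y$ be a nearest point of $R_t$, and let $e_0$ be the unit tangent of the geodesic from $x$ to $y$. We identify tangent spaces along this geodesic by parallel transport. Then $T_yM_t=e_0^\perp$. If $\alpha\le\eta$ is the angle between $e_0$ and the normal line at $x$, then
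\[
|\Na d|=\sin\alpha,\qquad\p_td=\langle\vec H(y),e_0\rangle-\langle\vec H(x),e_0\rangle .
\]

Let $e_1',e_2'$ be an orthonormal basis of $T_yM_t$ that diagonalizes $\langle\vec A_y,e_0\rangle$, with eigenvalues $\kappa_1,\kappa_2$. Let $e_1,e_2$ be their images under the rotation by $\alpha$ that carries $e_0^\perp$ to $T_xM_t$. If $e_i^\perp$ is the projection of $e_i$ to $e_0^\perp$, then
\[
\sum_i|e_i'-e_i^\perp|^2=(1-\cos\alpha)^2 .
\]
Put $b_i=-\operatorname{sgn}(\kappa_i)\min\{|\kappa_i|,K\}$. Move $x$ and $y$ along geodesics of $M_t$ with velocities $e_i$ and $(1+db_i)e_i'$. The distance between the moving points bounds $d$ from above. Use linear interpolation of the normal parts as a test field in the second variation formula. This gives
\begin{align*}
\Na^2d(e_i,e_i)\le{}&\frac{|(1+db_i)e_i'-e_i^\perp|^2}{d}-d\,\mathrm{sec}_y(e_i',e_0)+(1+db_i)^2\kappa_i\\
&-\langle\vec A_x(e_i,e_i),e_0\rangle+C_Kd\,(1-\cos\alpha+d).
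\end{align*}
Summing over $i$, we find
\[
(\p_t-\Delta)d\ge d\,\Ric_y(e_0,e_0)-d\sum_i\big(b_i^2+2b_i\kappa_i+db_i^2\kappa_i\big)-\frac{(1-\cos\alpha)^2}{d}-C_K(1-\cos\alpha+d^2).
\]
By the choice of $b_i$,
\[
-\big(b_i^2+2b_i\kappa_i+db_i^2\kappa_i\big)\ge(1-Kd)|b_i||\kappa_i|\ge(1-Kd)\min\{\kappa_i^2,K^2\}.
\]
Also $\sum_i\min\{\kappa_i^2,K^2\}\ge\min\{|A|^2(y),K^2\}$ and $1-\cos\alpha\le|\Na d|^2\le\eta^2$. Hence
\[
(\p_t-\Delta)d\ge d\big(q_K(y)-C_Kd\big)-(\eta^2+C_Kd)\frac{|\Na d|^2}{d}.
\]
If $d$ is so small that $\eta^2+C_Kd\le\eta$, this is (\ref{eq:logd}).

\section{Minimal surfaces near a stable minimal surface}\label{app:B}

The foliation in the next lemma is standard; compare \cite{BBN}.

\begin{lem}\label{lem:foliation}
Let $\Si$ be a connected closed two-sided stable minimal surface, with first eigenfunction $\phi>0$. There is a smooth function $w$ near $\Si$, with $\Na w\ne0$ and $\Si=\{w=0\}$, that has the following properties.
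\begin{enumerate}
\item[(1)] The leaf $\{w=s\}$ has mean curvature vector $b(s)\phi\,\Na w/|\Na w|$, where $b$ is smooth and $s\,b(s)\le C|s|^3$.
\item[(2)] Given $\Lambda_0$, there is $\ell_0>0$ such that $w$ does not change sign on any connected closed minimal surface of area at most $\Lambda_0$ contained in $\{|w|\le\ell_0\}$.
\end{enumerate}
\end{lem}

\begin{proof}
Since $\lambda=\lambda(\Si)\le0$, the operator $L$ is invertible on $\phi^\perp$. By the implicit function theorem there are $u_s\perp\phi$ and $b(s)$ such that the normal graph of $s\phi+u_s$ has mean curvature $b(s)\phi$. Moreover $u_s=O(s^2)$ and $b(s)=\lambda s+O(s^2)$. These graphs form a foliation, which proves (1).

For (2), let $\Gamma$ be such a minimal surface, suppose that $w$ changes sign on it, and put $\ell=\max_\Gamma|w|$. Let $Y=\Na w/|\Na w|^2$. In coordinates carried along the flow of $Y$, the metric has the form $g_w+|\Na w|^{-2}dw^2$. So the Lie derivative of $g$ along $Y$ has no mixed terms, and
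\[
\dv_\Gamma Y=-b(w)\phi/|\Na w|+O(|\Na^\Gamma w|^2).
\]
Now use $\int_\Gamma\dv_\Gamma(wY)=0$ and (1). For small $\ell$ this gives
\begin{equation}\label{eq:upper}
\int_\Gamma|\Na^\Gamma w|^2\le C\ell^3 .
\end{equation}

The range of $w$ on $\Gamma$ contains an interval of length $\ell$. Divide it into $J$ equal parts. The preimage of the interior of one part has area at most $\Lambda_0/J$. Let $h$ be a function of $w$ that vanishes outside this interior and equals one on its middle third, with $0\le h\le1$ and $|\Na^\Gamma h|\le3J\ell^{-1}|\Na^\Gamma w|$. Apply (\ref{eq:MS}) to $h^4$ and use H\"older's inequality. If $J=J(\Lambda_0)$ is large, the term without derivatives is absorbed, and by (\ref{eq:upper})
\[
\|h\|_{L^8(\Gamma)}\le C\|\Na^\Gamma h\|_{L^2(\Gamma)}\le C\ell^{1/2}.
\]
On the other hand, $h=1$ on the intersection of $\Gamma$ with a ball of radius comparable to $\ell$ centered on $\Gamma$. By the monotonicity formula, $\|h\|_{L^8(\Gamma)}\ge c\,\ell^{1/4}$. The two bounds are incompatible for small $\ell$.
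\end{proof}

\end{appendices}

\begin{thebibliography}{99}

\bibitem{BK} R. Bamler and B. Kleiner, \emph{On the multiplicity one conjecture for mean curvature flows of surfaces}, arXiv:2312.02106.

\bibitem{Brakke} K. Brakke, \emph{The motion of a surface by its mean curvature}, Princeton University Press, 1978.

\bibitem{BBN} H. Bray, S. Brendle and A. Neves, \emph{Rigidity of area-minimizing two-spheres in three-manifolds}, Comm. Anal. Geom. 18 (2010).

\bibitem{ChenSun} J. Chen and A. Sun, \emph{Mean curvature flow with multiplicity 2 convergence in closed manifolds}, preprint, 2024.

\bibitem{CMan} O. Chodosh and C. Mantoulidis, \emph{Minimal surfaces and the Allen--Cahn equation on 3-manifolds: index, multiplicity, and curvature estimates}, Ann. of Math. 191 (2020).

\bibitem{CS} H. I. Choi and R. Schoen, \emph{The space of minimal embeddings of a surface into a three-dimensional manifold of positive Ricci curvature}, Invent. Math. 81 (1985).

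\bibitem{Frankel} T. Frankel, \emph{On the fundamental group of a compact minimal submanifold}, Ann. of Math. 83 (1966).

\bibitem{GL} R. Gulliver and H. B. Lawson, \emph{The structure of stable minimal hypersurfaces near a singularity}, Proc. Sympos. Pure Math. 44 (1986).

\bibitem{HW} Y. Han and Z. Wang, \emph{Singularities of mean curvature flow with bounded total curvature II: multiplicity one}, arXiv:2611.29956.

\bibitem{HeW} O. Hershkovits and B. White, \emph{Avoidance for set-theoretic solutions of mean-curvature-type flows}, Comm. Anal. Geom. 31 (2023).

\bibitem{Hui} G. Huisken, \emph{Asymptotic behavior for singularities of the mean curvature flow}, J. Differential Geom. 31 (1990).

\bibitem{Ilm94} T. Ilmanen, \emph{Elliptic regularization and partial regularity for motion by mean curvature}, Mem. Amer. Math. Soc. 108 (1994).

\bibitem{Ilm95} T. Ilmanen, \emph{Singularities of mean curvature flow of surfaces}, preprint, 1995; arXiv:2601.21133.

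\bibitem{KT} K. Kasai and Y. Tonegawa, \emph{A general regularity theory for weak mean curvature flow}, Calc. Var. Partial Differential Equations 50 (2014).

\bibitem{LW1} H. Li and B. Wang, \emph{The extension problem of the mean curvature flow (I)}, Invent. Math. 218 (2019).

\bibitem{LW2} H. Li and B. Wang, \emph{On Ilmanen's multiplicity-one conjecture for mean curvature flow with type-I mean curvature}, J. Eur. Math. Soc. 24 (2022).

\bibitem{MiS} J. Michael and L. Simon, \emph{Sobolev and mean-value inequalities on generalized submanifolds of $\RR^n$}, Comm. Pure Appl. Math. 26 (1973).

\bibitem{MS} A. Mramor and A. Sun, \emph{On the long-time limit of the mean curvature flow in closed manifolds}, preprint, 2025.

\bibitem{Alt} \emph{Multiplicity one for mean curvature flow of surfaces at the first singular time}, arXiv:2612.16874.

\bibitem{Sharp} B. Sharp, \emph{Compactness of minimal hypersurfaces with bounded index}, J. Differential Geom. 106 (2017).

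\bibitem{Simon83} L. Simon, \emph{Asymptotics for a class of non-linear evolution equations, with applications to geometric problems}, Ann. of Math. 118 (1983).

\bibitem{Simon93} L. Simon, \emph{Existence of surfaces minimizing the Willmore functional}, Comm. Anal. Geom. 1 (1993).

\bibitem{Ton} Y. Tonegawa, \emph{A second derivative H\"older estimate for weak mean curvature flow}, Adv. Calc. Var. 7 (2014).

\bibitem{WZ} Z. Wang and X. Zhou, \emph{Existence of four minimal spheres in $S^3$ with a bumpy metric}, preprint, 2023.

\bibitem{White87} B. White, \emph{Curvature estimates and compactness theorems in 3-manifolds for surfaces that are stationary for parametric elliptic functionals}, Invent. Math. 88 (1987).

\bibitem{White00} B. White, \emph{The size of the singular set in mean curvature flow of mean-convex sets}, J. Amer. Math. Soc. 13 (2000).

\bibitem{Zhou} X. Zhou, \emph{On the multiplicity one conjecture in min-max theory}, Ann. of Math. 192 (2020).

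\end{thebibliography}

\end{document}
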